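\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\calclayout

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\N}{\mathfrak{F}}
\newcommand{\f}{\mathfrak{f}_{\chi}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
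\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\co}{co}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Non-Vanishing of Almost All Dirichlet Twists]
{Non-Vanishing of Almost All Dirichlet Twists of Odd Prime Power Order of $L$-Functions of Elliptic Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E/\Q$ be an elliptic curve with $L(E,1)\neq0$. For all but finitely many primes $\ell$ we prove that $L(E,1,\chi)\neq0$ for $100\%$ of the Dirichlet characters $\chi$ of order $\ell^m$, ordered by conductor. The proportion of exceptions up to $X$ is $O((\log X)^{-c})$. For a curve of arbitrary rank the same holds for a set of primes $\ell$ of density one.
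\end{abstract}

\maketitle

\section{Introduction.}

Fix an elliptic curve $E$ over $\Q$ of conductor $N_E$, with $L$-function $L(E,s)=\sum a_nn^{-s}$. If $\chi$ is a primitive Dirichlet character of conductor $\f$, then the series
\[
L(E,s,\chi)=\sum_{n\geq1}\chi(n)a_nn^{-s}
\]
extends to an entire function, because $E$ is modular. As in the paper of Fearnley, Kisilevsky and Kuwata \cite{FKK}, we write $\X(d)$ for the set of primitive characters of exact order $d$, and we put
\[
\N_E(d,X)=\#\{\chi\in\X(d)\mid \f\leq X\text{ and }L(E,1,\chi)=0\}.
\]
In this paper $d=\ell^m$ is a power of an odd prime. The size of the whole family is then
\begin{equation}\label{total}
\#\{\chi\in\X(\ell^m)\mid\f\leq X\}\asymp X(\log X)^{m-1}
\end{equation}
(see \cite[\S1.1]{KN}). The functional equation forces no central zeros in this family, and one expects the vanishing twists to have density zero.

Theorem A of \cite{FKK} states that if $L(E,1)\neq0$, then for all but finitely many $\ell$ there are $\gg X/\log X$ non-vanishing twists of order $\ell$ and prime conductor below $X$. The twists found there, and in the later work reviewed in \S2, have density zero in $\X(\ell)$. We show that the non-vanishing twists have density one.

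Let $\Omega_E$ be the real N\'eron period of $E$ and let $c_p$ be its Tamagawa numbers. Our results, proved in \S6 and \S8, are as follows.

\begin{mainthm}\label{thmA}
Let $\ell$ be an odd prime such that $E[\ell]$ is irreducible. If $\ell=3$, assume that the reduction of $E$ at $3$ is multiplicative or potentially good. Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $L(E,1)\neq0$ and $\ord_\ell\bigl(L(E,1)/\Omega_E\bigr)\leq\ord_\ell\bigl(\#\Sha(E)\prod_pc_p\bigr)$;
\item[(b)] $E$ has complex multiplication;
\item[(c)] $\ell\geq5$ is a good ordinary prime and $G_\Q\to\Aut E[\ell]$ is surjective.
\end{enumerate}
Then for every $m\geq1$ there is a constant $c>0$ such that
\[
\N_E(\ell^m,X)\ll X(\log X)^{m-1-c}.
\]
In particular $L(E,1,\chi)\neq0$ for $100\%$ of the characters $\chi$ of order $\ell^m$.
\end{mainthm}

The module $E[\ell]$ is irreducible for $\ell>163$ \cite{Ma}, and (a) holds whenever $L(E,1)/\Omega_E$ is an $\ell$-adic unit. So the theorem applies to \emph{all but finitely many $\ell$} if $L(E,1)\neq0$ or if $E$ has complex multiplication. By (c) and Serre's theorems \cite{Se1,Se2}, it applies to \emph{every} $E$ for a set of primes $\ell$ of density one. The inequality in (a) is a part of the Birch and Swinnerton-Dyer formula, a proof of which in analytic rank at most one is announced in \cite{OA3}. Granting that result, which we do not use, condition (a) is simply $L(E,1)\neq0$.

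Theorem~\ref{thmA} is the combination of two statements about the $\ell$-primary Selmer group $\Sel(\chi)$ of the twist of $E$ by $\chi$, defined in \S3.

\begin{mainthm}\label{thmB}
Let $\ell$ be an odd prime such that $E[\ell]$ is irreducible, and let $m\geq1$. There is a constant $c>0$ such that
\[
\#\{\chi\in\X(\ell^m)\mid\f\leq X,\ \Sel(\chi)\text{ is infinite}\}\ll X(\log X)^{m-1-c}.
\]
\end{mainthm}

\begin{mainthm}\label{thmC}
Let $E$ and $\ell$ be as in Theorem~\ref{thmA}, and let $\chi$ be any character of $\ell$-power order. If $\Sel(\chi)$ is finite, then $L(E,1,\chi)\neq0$.
\end{mainthm}

The random matrix heuristics of David, Fearnley and Kisilevsky \cite{DFK} predict much more: $\N_E(\ell,X)$ should be $X^{1/2+o(1)}$ for $\ell=3$, should be $X^{o(1)}$ for $\ell=5$, and should be bounded for $\ell\geq7$. We are far from these bounds. Our exceptional set is also too large to yield anything new about prime conductors. Finally, density one is expected for every $E$ and every $d\geq3$. We do not treat orders other than odd prime powers, nor primes $\ell$ for which $E$ has a rational $\ell$-isogeny.

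\section{Earlier Results}

For quadratic characters, Smith \cite{Sm1,Sm2,Sm3} proved that the $2^\infty$-Selmer corank is $0$ for half of the twists and $1$ for the other half. The corresponding statement for $L$-functions is Goldfeld's conjecture, and it is deduced from a converse theorem in \cite{OA1}.

For characters of order $\ell\geq3$, the argument of \cite{FKK} is a congruence between the algebraic parts of $L(E,1,\chi)$ and $L(E,1)$. It gives no information once $\f$ has a good prime factor $p\neq\ell$ with $a_p\equiv2\bmod\ell$, and almost every conductor has such a factor. Kriz and Nordentoft \cite{KN} assembled the twists supported on the other primes, which they call \emph{orderly}, into an $\ell$-adic measure. They obtained $\gg X/(\log X)^{1-\alpha}$ non-vanishing twists in many new cases, including curves of positive rank and composite orders. For prime order their $\alpha$ is less than $1$.

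On the algebraic side, Smith \cite{Sm2} explains that, under technical conditions, his method shows that the rank grows by at most $\ell-1$ in $100\%$ of cyclic extensions of degree $\ell$. He records the expectation that it does not grow at all. Keliher and Park \cite{KP} bound the probability of rank growth under the Extended Riemann Hypothesis.

The proof of Theorem~\ref{thmB} borrows three ideas from Smith \cite{Sm1}: cutting the family into grids, taking differences over cubes in a grid, and bilinear equidistribution of symbols attached to pairs of primes. The use of orderly primes follows \cite{KN}, and the local conditions are those of Mazur and Rubin \cite{MR}. Unlike Smith, we compute no Cassels--Tate pairings. We describe a residual Selmer group over a large abelian field by a matrix over a group ring. A box norm estimate then shows that \emph{every} lift of this matrix to characteristic zero is non-singular at most characters.

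Theorem~\ref{thmC} rests on Kato's zeta elements \cite{Ka}, and in cases (b) and (c) on the main conjectures proved by Burungale--Tian \cite{BT} and by Burungale--Castella--Skinner \cite{BCS}. To pass from $E$ to its twists we need an equivariant integrality statement, Theorem~\ref{integral}. For $\ell\geq5$ and Galois image containing $\mathrm{SL}_2(\Z_\ell)$, a result of this kind was proved by Bullach and Burns \cite{BB} using Kolyvagin systems. We give a different proof, which allows $\ell=3$ and small image. It uses a limit over auxiliary primes in the manner of Taylor and Wiles \cite{TW}. Limits of this sort also occur in the converse theorem of \cite{OA2} for elliptic curves over $\Q$.

\section{Selmer Groups of Twists}

From now on $\ell$ is an odd prime, $W=E[\ell]$ is irreducible, and $d=\ell^m$. We put
\[
\F=\F_\ell,\qquad F=\Q(W,\mu_d),\qquad\OO=\Z_\ell[\zeta_d],\qquad\pi=\zeta_d-1,
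\]
and $\e(t)=\exp(2\pi it/\ell)$ for $t\in\F$, where $\pi$ has its usual meaning in this last formula only. A character with $\chi^d=1$ is regarded as a homomorphism $G_\Q\to\OO^\times$. The congruence $\chi\equiv1+\pi h_\chi\bmod\pi^2$ defines a homomorphism $h_\chi:G_\Q\to\F$, and $h_{\chi\chi'}=h_\chi+h_{\chi'}$.

Let $T$ be the $\ell$-adic Tate module of $E$, and let
\[
T_\chi=T\otimes\OO(\chi),\qquad V_\chi=T_\chi\otimes\Q_\ell,\qquad A_\chi=V_\chi/T_\chi.
\]
Thus $A_\chi[\pi]\cong W$. For a number field $K$, the group $\Sel(K,\chi)\subset H^1(K,A_\chi)$ consists of the classes which at every finite place $v$ lie in the image of the Bloch--Kato subspace $H^1_f(K_v,V_\chi)$. Recall that $H^i(K_v,V_\chi)=0$ for $i=0,2$, and also for $i=1$ if $v\nmid\ell$. We write $\Sel(\chi)=\Sel(\Q,\chi)$. This group is finite if and only if $H^1_f(\Q,V_\chi)=0$.

\begin{lem}\label{image}
The module $W$ is absolutely irreducible, and $H^1(F/\Q,W)=0$. There is an element $\sigma\in G_{\Q(\mu_\ell)}$ with $W^\sigma=0$ which is trivial on every pro-$\ell$ extension of $\Q(\mu_\ell)$.
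\end{lem}

\begin{proof}
Complex conjugation has eigenvalues $1$ and $-1$, which gives the first claim. The image of $G_\Q$ in $\Aut W$ either has order prime to $\ell$, or contains $\mathrm{SL}_2(\F)$ and hence $-1$ \cite[Prop.~15]{Se1}. In both cases $H^1(\Q(W)/\Q,W)=0$. The group $\Gal(F/\Q(W))$ is central in $\Gal(F/\Q)$, so it has no non-zero equivariant map to $W$. This gives the second claim.

The image of $G_{\Q(\mu_\ell)}$ is normal in that of $G_\Q$, and it is non-trivial because the latter is not abelian. By irreducibility it is not an $\ell$-group. So it contains an element $\neq1$ of order prime to $\ell$. This element has determinant $1$, and therefore has no eigenvalue $1$. Take for $\sigma$ the prime-to-$\ell$ part of a lift.
\end{proof}

A prime $q\nmid N_E$ is \emph{orderly} if $q\equiv1\bmod\ell$ and Frobenius at $q$ fixes no non-zero vector of $W$. An $\ell$-group acting on a non-zero $\F$-vector space has non-zero invariants. Hence, by local duality and the Euler characteristic formula,
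\begin{equation}\label{acyclic}
H^i(K_v,W)=0\quad(i=0,1,2)
\end{equation}
if $K/\Q$ is an abelian $\ell$-extension and $v$ lies over an orderly prime.

Fix an isomorphism $\mu_\ell\cong\F$, and let $e:W\times W\to\F$ be the Weil pairing. It is alternating, so the local Tate pairings $\langle\ ,\ \rangle$ on $H^1(\Q_v,W)$ are symmetric. Let $p\nmid N_E$ be a prime with $p\equiv1\bmod\ell$, and let $\sigma$ be a Frobenius element at $p$. Then $\dim H^1(\Q_p,W)=2\dim W^\sigma$. For a suitable generator $\tau$ of tame inertia, every class $w$ has $w(\tau)\in W^\sigma$, and
\begin{equation}\label{tame}
\langle c,w\rangle=e(c(\sigma),w(\tau))\qquad\text{if $c$ is unramified.}
\end{equation}

Let $D_v(\chi)\subset H^1(\Q_v,W)$ be the inverse image of the Selmer condition in $H^1(\Q_v,A_\chi)$. The next lemma is well known; compare \cite{MR}.

\begin{lem}\label{local}
We have $D_v(\chi)^\perp=D_v(\chi)$. If $p\nmid\ell N_E$ and $\chi$ has order $d$ on inertia at $p$, then $D_p(\chi)$ contains no non-zero unramified class.
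\end{lem}

\begin{proof}
Local duality gives $D_v(\chi)^\perp=D_v(\chi^{-1})$; see \cite[Lemma 1.3.8, Prop.~1.4.3]{Ru}. The automorphism $\zeta_d\mapsto\zeta_d^{-1}$ induces an isomorphism $A_\chi\to A_{\chi^{-1}}$ of Galois modules over $\Z_\ell$. It preserves the Selmer conditions and acts on $W$ by a scalar, so $D_v(\chi^{-1})=D_v(\chi)$.

Under the second hypothesis $\chi(\tau)-1$ is a unit times $\pi$, so $H^0(\Q_p,A_\chi)\subset A_\chi[\pi]$. A class in $D_p(\chi)$ is the coboundary of some $u\in A_\chi$ with $\pi u\in H^0(\Q_p,A_\chi)$. Its value at $\tau$ is a unit times $\pi u$. If this is zero, then $u\in W$ and the class is trivial.
\end{proof}

\begin{lem}\label{lift}
Let $G$ be a finite abelian group, let $\mathcal S$ be an $\ell$-power torsion $\OO[G]$-module, and let $\bar\Phi\in M_n(\F[G])$. Suppose that $\mathcal S[\pi]$ embeds in the kernel of $\bar\Phi$ on $\F[G]^n$. Then $\bar\Phi$ has a lift $\Phi\in M_n(\OO[G])$ such that $\det\rho(\Phi)=0$ for every character $\rho:G\to\OO^\times$ whose eigenspace in $\mathcal S$ is infinite.
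\end{lem}

\begin{proof}
The $\OO[G]$-module $I=\OO[G]\otimes\Q_\ell/\Z_\ell$ is injective, its endomorphism ring is $\OO[G]$, and $I[\pi]\cong\F[G]$. The given embedding extends to a map $\mathcal S\to I^n$, which is again injective. Regard it as an inclusion. Any lift $\Phi'$ of $\bar\Phi$ kills $\mathcal S[\pi]$, so $\pi s\mapsto\Phi's$ is a well defined map $\pi\mathcal S\to I^n$. Extend it to an endomorphism $\Psi$ of $I^n$. Then $\Phi=\Phi'-\pi\Psi$ kills $\mathcal S$. The $\rho$-eigenspace of $I^n$ is isomorphic to $(\OO\otimes\Q_\ell/\Z_\ell)^n$, and $\Phi$ acts on it by $\rho(\Phi)$. The kernel there is finite unless $\det\rho(\Phi)=0$.
\end{proof}

\section{Grids of Characters}

In \S\S4--6 the number $X$ is large, and implied constants depend only on $E$ and $d$. Put $\LL=\log X$ and $\lambda=\log\LL$, and let
\[
\kappa=\frac1{[F:\Q]},\qquad\beta=\frac{\kappa}{150m},\qquad M=3m\beta\lambda,\qquad k=\Bigl\lfloor\frac{\kappa\beta\lambda}{20\log d}\Bigr\rfloor.
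\]
Then $k\asymp\lambda$ and
\begin{equation}\label{ksmall}
2^k\leq d^k\leq\LL^{\beta/20}.
\end{equation}

By an \emph{interval} we mean one of the sets $\bigl(\exp(i/\LL),\exp((i+1)/\LL)\bigr]$ with $i\geq1$. Its \emph{scale} is the number $s$ with $i/\LL=\LL^s$, and the scale of a prime is that of its interval. By the Chebotarev theorem for the fixed field $F$, with the classical error term, an interval of scale $s\in(\beta/2,1]$ and right end point $t$ contains $\gg t/\LL^2$ primes with any given Frobenius class in $F$.

Write $\chi\in\X(d)$ as the product of its components $\chi_p$ at the primes $p\mid\f$. We call such a prime
\begin{itemize}
\item \emph{large} if its scale exceeds $\beta$;
\item \emph{special} if it is large, splits completely in $F$, and $\chi_p$ has order $d$;
\item \emph{auxiliary} if it is orderly, has scale in $(\beta/2,\beta]$, and $\chi_p$ has order $d$.
\end{itemize}
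The \emph{windows} are the ranges of scales $(-\infty,\beta]$ and $(i\beta,(i+1)\beta]$ for $1\leq i<1/\beta$. We say that $\chi$ is \emph{typical} if
\begin{enumerate}
\item each window contains at most $M$ prime factors of $\f$;
\item there are at least $\kappa\lambda/2$ special primes;
\item there are at least $k$ auxiliary primes;
\item no interval of scale greater than $\beta/2$ contains two prime factors of $\f$.
\end{enumerate}

\begin{lem}\label{typical}
For some $c>0$, all but $O(X\LL^{m-1-c})$ of the $\chi\in\X(d)$ with $\f\leq X$ are typical.
\end{lem}

\begin{proof}
Let $\mathcal E$ be a set of non-trivial characters of prime conductor at most $X$ and order dividing $d$. Let $\mu$ be the sum of the reciprocals of their conductors, and let $\omega(\chi)$ be the number of components of $\chi$ in $\mathcal E$. The number of non-trivial characters modulo $p$ of order dividing $d$ has mean value $m$ over the primes. For $0<t\leq2$, the standard upper bound for sums of non-negative multiplicative functions \cite[Theorem 01]{HT} therefore gives
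\[
\sum_{\chi^d=1,\ \f\leq X}t^{\omega(\chi)}\ll X\LL^{m-1}\exp((t-1)\mu).
\]
Taking $t=1/2$ and $t=2$, we see that $\mu/2\leq\omega(\chi)\leq2\mu$ with $O(X\LL^{m-1}\exp(-\mu/7))$ exceptions. For a window we have $\mu=m\beta\lambda+O(1)$. For the special primes $\mu\geq\kappa\lambda$. For the auxiliary primes $\mu\geq\kappa\beta\lambda-O(1)$, by Lemma~\ref{image}. This settles (1), (2) and (3). Condition (4) fails for $\ll X\LL^{m-1}\sum1/pp'$ characters, where $p,p'\leq X$ run over pairs in a common interval of scale greater than $\beta/2$. This sum is $O(\lambda/\LL)$.
\end{proof}

Let $\chi$ be typical with $\f\leq X$, and write
\begin{equation}\label{factor}
\chi=\chi_*\cdot\eta_1\cdots\eta_k\cdot\chi_1\cdots\chi_r.
\end{equation}
Here $\eta_1,\dots,\eta_k$ are the components at the $k$ smallest auxiliary primes, and $\chi_1,\dots,\chi_r$ are those at the large primes $p_1,\dots,p_r$. Note that $r\ll\lambda$. Let $\Xi_i$ be the set of all characters of order $d$ whose conductor is an orderly prime in the same interval as the conductor of $\eta_i$. Let $I_a$ be the interval of $p_a$, let $s_a$ be its scale, and fix an element $g_a\in\Gal(F/\Q)$ of the Frobenius class of $p_a$.

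The \emph{grid} of $\chi$ is the set of all products \eqref{factor} in which $\chi_*$ is unchanged, $\eta_i$ runs over $\Xi_i$, and $\chi_a$ runs over the characters of the same order as before whose conductor is a prime in $I_a$ with the Frobenius class of $g_a$. Two grids are equal or disjoint, and their members have order $d$ and conductor at most $2X$. By \eqref{total} and Lemma~\ref{typical}, Theorem~\ref{thmB} is a consequence of the following statement.

\begin{prop}\label{gridprop}
In every grid, the proportion of $\chi$ for which $\Sel(\chi)$ is infinite is $O(\LL^{-\kappa/2}+\ell^{-k/2})$.
\end{prop}

\section{Equidistribution of Symbols}

Fix a grid. For $a=1,\dots,r$ independently, choose $p_a$ uniformly among the primes allowed in $I_a$. Then choose a prime $\PP_a$ over $p_a$ uniformly among those whose Frobenius element in $F$ is exactly $g_a$. Here $\PP_a$ is a prime of a finite Galois extension of $\Q$ which contains all the number fields used below, and each such prime is extended to $\overline\Q$ in a fixed way. Let $\sigma_a$ and $\tau_a$ be elements of its decomposition group as in \eqref{tame}. We write $\PP=(\PP_a)$, and $\E$ denotes an average.

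Only finitely many classes of $H^1(\Q,W)$ are unramified outside $\ell N_E$. By Lemma~\ref{image} and the Chebotarev theorem, each non-zero one is non-trivial at some prime. Let $S_0$ consist of one such prime for each class, together with the primes dividing $\ell N_E$. Let $S$ be the union of $S_0$ and the primes at which $\chi_*$ ramifies. Then $\#S\leq M+O(1)$, and $S$ meets none of the intervals in which the members of the grid vary.

Put $H=\bigoplus_{v\in S}H^1(\Q_v,W)$. The global classes unramified outside $S$ inject into $H$. By Poitou--Tate duality their image $W_0$ satisfies $W_0^\perp=W_0$, so $\dim W_0\leq2M+O(1)$. For $a\geq1$ let $W_a=W^{g_a}$, and put
\[
\V=W_0\oplus W_1\oplus\dots\oplus W_r.
\]
Set $s_0=\beta$. Two indices $a,b\in\{0,\dots,r\}$ are \emph{separated} if $|s_a-s_b|\geq\beta$.

\subsection{The symbols}
An abelian $\ell$-extension $K/\Q$ is \emph{admissible} if it is ramified only at orderly primes, and the primes of $S$ and $p_1,\dots,p_r$ split completely in it. Then $K\cap F=\Q$. Let $G=\Gal(K/\Q)$, and let $\HH_K\subset H^1(K,W)$ be the group of classes unramified outside $S\cup\{p_1,\dots,p_r\}$. Having fixed places of $\overline\Q$ over $S$, we obtain a map $\loc_S:\HH_K\to H$.

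Let $U$ be a complement of $W_0$ in $H$. The \emph{coordinates} of $c\in\HH_K$ are
\[
\co_U(c)=(x_0,c(\tau_1),\dots,c(\tau_r))\in\V,\qquad\text{where }x_0\equiv\loc_Sc\bmod U.
\]

\begin{lem}\label{coord}
The map $c\mapsto\sum_{\gamma\in G}\co_U(\gamma^{-1}c)\otimes\gamma$ is an isomorphism of $\F[G]$-modules $\HH_K\to\V\otimes\F[G]$.
\end{lem}

\begin{proof}
Consider a $G$-invariant class in the kernel. It comes from a class over $\Q$, because $W^{G_K}=0$. By \eqref{acyclic} that class is unramified outside $S$. Its localization lies in $W_0\cap U=0$, so it is zero. As $G$ is an $\ell$-group, the map is injective. By Poitou--Tate duality over $K$, the image of $\HH_K$ in the sum of the local cohomology groups over $S\cup\{p_1,\dots,p_r\}$ has half the dimension of that sum. Hence $\dim\HH_K\geq\#G\cdot\dim\V$.
\end{proof}

For $x\in\V$ let $c_x$ be the class which maps to $x\otimes1$. The space $U^\perp$ is also a complement of $W_0$, and we let $c_x^*$ be the class defined in the same way with $U^\perp$ in place of $U$. If $x\in W_b$, then $c_x$ and $c_x^*$ do not depend on the primes $\PP_a$ with $a\neq b$. This follows from the lemma applied with those primes omitted.

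Let $j\geq0$, and let $\phi=h_1\cdots h_j:G\to\F$ be the pointwise product of $j$ homomorphisms, with $\phi=1$ if $j=0$. Thus $\phi(\gamma^{-1})=(-1)^j\phi(\gamma)$. Put $c^\phi=\sum_\gamma\phi(\gamma)\gamma^{-1}c$. Then
\begin{equation}\label{cophi}
\co_U(\gamma c_x^\phi)=\phi(\gamma)x\qquad(\gamma\in G).
\end{equation}
For $x,y\in\V$ we define the \emph{symbol}
\[
\Theta_\phi(x,y)=\langle\loc_Sc_x^\phi,y_0\rangle+\sum_{a=1}^re\bigl(c_x^\phi(\sigma_a),y_a\bigr).
\]
By \eqref{cophi} and Lemma~\ref{coord}, it does not change if $K$ is replaced by a larger admissible field. It is the sum of the terms $\Theta_\phi(x_b,y_a)$ for $0\leq a,b\leq r$, and such a term involves no random primes other than $\PP_a$ and $\PP_b$.

Let $F_a\subset F$ be the fixed field of $g_a$. For $a\geq1$ and $b\neq a$ put
\begin{equation}\label{xi}
\xi_{ab}(\sigma)=e\bigl(c_{x_b}^\phi(\sigma),y_a\bigr)-(-1)^je\bigl((c_{y_b}^*)^\phi(\sigma),x_a\bigr)\qquad(\sigma\in G_{KF_a}).
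\end{equation}
The group $G_{KF_a}$ fixes $x_a$ and $y_a$ and preserves $e$. So $\xi_{ab}$ is a homomorphism, and it does not depend on $\PP_a$.

\begin{lem}\label{recip}
We have $\Theta_\phi(x_b,y_a)+\Theta_\phi(x_a,y_b)=\xi_{ab}(\sigma_a)$.
\end{lem}

\begin{proof}
The first term of $\xi_{ab}(\sigma_a)$ is $\Theta_\phi(x_b,y_a)$. For the second, we use the fact that the local pairings of $c=c_{x_a}^\phi$ and $c'=c_{y_b}^*$ over $K$ have sum zero. The places over a split prime $v$ contribute $\sum_\gamma\langle\loc_v\gamma c,\loc_v\gamma c'\rangle$, and only the primes of $S$ and $p_a$, $p_b$ can contribute. Every $\loc_S\gamma c$ lies in $U$, and $\co_{U^\perp}(\gamma c')=0$ for $\gamma\neq1$. Hence, whether $b=0$ or $b\geq1$, the places not over $p_a$ contribute $\Theta_\phi(x_a,y_b)$. By \eqref{tame} and \eqref{cophi}, the places over $p_a$ contribute
\[
\sum_\gamma\phi(\gamma)\,e\bigl((\gamma c')(\sigma_a),x_a\bigr)=(-1)^je\bigl((c')^\phi(\sigma_a),x_a\bigr).\qedhere
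\]
\end{proof}

\subsection{Sums over primes}
We use the prime number theorem for Hecke characters in the following form \cite[Theorems 5.13 and 5.35]{IK}. Let $\alpha$ be a non-real character of finite order of a number field of degree $n$, and let $\mathfrak q$ be its analytic conductor. Then, with absolute constants,
\begin{equation}\label{pnt}
\sum_{N\mathfrak a\leq t}\Lambda(\mathfrak a)\alpha(\mathfrak a)\ll t\,(n\log t\mathfrak q)^4\exp\Bigl(\frac{-c\,n^{-4}\log t}{\sqrt{\log t}+3\log\mathfrak q}\Bigr).
\end{equation}

\begin{lem}\label{primes}
Let $K/\Q$ be an abelian $\ell$-extension of degree at most $d^k$, ramified only at $O(\lambda)$ orderly primes of scale at most $\beta$. Suppose that $s_a\geq s_b+\beta$ and $W_a\neq0$. Let $\xi:G_{KF_a}\to\F$ be a homomorphism which is non-zero on $G_{KF}$, and is unramified outside $O(\lambda)$ rational primes of scale at most $s_b$. Then
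\[
\E_{\PP_a}\bigl[\one_{p_a\text{ splits in }K}\;\e(\xi(\sigma_a))\bigr]\ll\exp(-\LL^{\beta/2}).
\]
\end{lem}

\begin{proof}
The element $g_a$ fixes $\mu_\ell$ and a non-zero vector of $W$, so it is unipotent on $W$. Hence $KF/KF_a$ is cyclic of $\ell$-power degree. If $p_a$ splits completely in $K$, then the prime of $KF_a$ below $\PP_a$ has degree one, norm in $I_a$, and Frobenius element $g_a$ in $KF$. All primes with these properties occur with the same probability, because the number of them over $p_a$ does not depend on $p_a$. This probability is $\ll\LL^2/t$, where $t=\sup I_a$.

Detect the Frobenius condition by the characters of $\Gal(KF/KF_a)$. Their products with $\e\circ\xi$ are non-trivial characters of odd order, so they are not real. They have $n\ll d^k$. The usual bound for a discriminant in terms of the degree and the ramified primes gives $\log\mathfrak q\ll d^k\lambda^2\LL^{s_b}$. Since $s_a\geq s_b+\beta\geq2\beta$, the absolute value of the exponent in \eqref{pnt} is
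\[
\gg d^{-5k}\lambda^{-2}\LL^\beta\geq\LL^{2\beta/3},
\]
by \eqref{ksmall}. Prime powers and primes of higher degree contribute $O(n\sqrt t\log t)$ to \eqref{pnt}. Partial summation completes the proof.
\end{proof}

We call a pair $(x,y)\in\V^2$ \emph{$j$-generic} if one of the following holds:
\begin{enumerate}
\item[(G1)] there are separated indices $a,b\geq1$ with $x_b\otimes y_a\neq(-1)^jy_b\otimes x_a$ in $W\otimes W$;
\item[(G2)] one of $x,y$ is a non-zero element of $W_0$, and the other has a non-zero component at an index $a$ separated from $0$.
\end{enumerate}
Let $0\leq j\leq k$ and $\eta,\eta'\in\Xi_1\times\dots\times\Xi_j$. Let $K(\eta,\eta')$ be the field cut out by the characters $\eta_i'/\eta_i$, and let $\phi=\prod_{i\leq j}(h_{\eta_i'}-h_{\eta_i})$. We define a function of $\PP$ by
\[
\B_j(U,x,y)=\E_{\eta,\eta'}\bigl[\one_{K(\eta,\eta')\text{ admissible}}\;\e(\Theta_\phi(x,y))\bigr].
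\]
For $j=0$ this is just $\e(\Theta_1(x,y))$, with $K=\Q$.

\begin{prop}\label{equi}
If $(x,y)$ is $j$-generic, then $\E_\PP\,\B_j(U,x,y)\ll\exp(-\LL^{\beta/3})$.
\end{prop}

\begin{proof}
The probability that $\eta_i$ and $\eta_i'$ have the same conductor for some $i$ is $\ll\exp(-\LL^{\beta/3})$. Fix $\eta,\eta'$ for which this does not happen, and for which $S$ splits in $K=K(\eta,\eta')$. The factors of $\phi$ are then ramified at disjoint non-empty sets of primes. So they are linearly independent, and $\phi\neq0$. It remains to average $\e(\Theta_\phi(x,y))$ over $\PP$, against the product of the indicator functions that the $p_a$ split in $K$.

In case (G2), fix all the primes except $\PP_a$. By Lemma~\ref{recip}, the symbol is $\xi_{a0}(\sigma_a)$ plus a constant. One of the terms of \eqref{xi} vanishes. The other has the form $\pm e(c(\sigma),u)$ with $u\neq0$, and $c\neq0$ by \eqref{cophi}. By Lemma~\ref{image}, the restriction of $c$ to $G_{KF}$ is non-zero, and its image is therefore all of $W$. So Lemma~\ref{primes} applies.

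In case (G1) we may assume that $s_a\geq s_b+\beta$. Fix all the primes except $\PP_a$ and $\PP_b$. By Lemma~\ref{recip} the remaining average is
\[
\E\bigl[f(\PP_a)\,g(\PP_b)\,\e(\xi_{ab}(\sigma_a))\bigr],
\]
where $f$ and $g$ are bounded by $1$ and are supported on primes which split in $K$. By the Cauchy--Schwarz inequality, the square of its absolute value is at most
\begin{equation}\label{cs}
\E_{\PP_b,\PP_b'}\Bigl|g(\PP_b)g(\PP_b')\,\E_{\PP_a}\bigl[\one_{p_a\text{ splits in }K}\;\e\bigl((\xi_{ab}-\xi_{ab}')(\sigma_a)\bigr)\bigr]\Bigr|,
\end{equation}
where $\xi_{ab}'$ is attached to $\PP_b'$. Let $u\in G_\Q$ have image $\gamma$ in $G$. From \eqref{cophi} we get
\[
\xi_{ab}(u\tau_bu^{-1})=\phi(\gamma^{-1})\bigl(e(ux_b,y_a)-(-1)^je(uy_b,x_a)\bigr).
\]
We can prescribe $\gamma$ and the action of $u$ on $W$ independently, and these actions span $\End W$. By (G1) the value is non-zero for some $u$. If $p_b'\neq p_b$, then $\xi_{ab}'$ vanishes on $u\tau_bu^{-1}\in G_{KF}$, so Lemma~\ref{primes} applies to $\xi_{ab}-\xi_{ab}'$. The probability that $p_b'=p_b$ is $\ll\LL^2\exp(-\LL^\beta)$. Hence \eqref{cs} is $\ll\exp(-\LL^{\beta/2})$.
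\end{proof}

\section{Finiteness of Selmer Groups}

In this section we prove Proposition~\ref{gridprop}, and with it Theorem~\ref{thmB}. We call $x\in\V$ \emph{spread} if it has non-zero components at three pairwise separated indices $\geq1$.

\begin{lem}\label{spread}
Let $x$ be spread. There is a subspace $\Y_j(x)\subset\V$, of codimension $0$ for odd $j$ and $1$ for even $j$, such that $(x,y)$ is $j$-generic for all non-zero $y\in\Y_j(x)$.
\end{lem}

\begin{proof}
Fix three indices as in the definition. Every index, including $0$, is separated from one of them. Suppose that $(x,y)$ does not satisfy (G1). For distinct $a,b$ among the three, we find that $y_a=t_ax_a$ with $t_a=(-1)^jt_b$. So the three scalars have a common value $t$, and $t=0$ if $j$ is odd. Comparing any other index with one of the three, we obtain $y_a=tx_a$ for all $a\geq1$.

For odd $j$ put $\Y_j(x)=\V$. For even $j$ take a hyperplane which contains $W_0$ but not $x$. If $y\in\Y_j(x)$ fails (G1), then in both cases $t=0$ and $y\in W_0$. So $y=0$ or (G2) holds.
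\end{proof}

\begin{lem}\label{levelzero}
With probability $1-O(\LL^{-\kappa/2})$, the tuple $\PP$ has the following property. If $c\in\HH_\Q$ is non-zero, and is locally trivial at each special prime at which it is unramified, then $\co_U(c)$ is spread.
\end{lem}

\begin{proof}
The property does not depend on $U$, which we fix. If $x$ is not spread, then the scales $s_a$ with $a\geq1$ and $x_a\neq0$ lie in two ranges of length $\beta$, and hence in four windows. The number of such $x$ is therefore $\ll\ell^{\dim W_0+8M}\ll\ell^{10M}$.

Fix such an $x\neq0$. Choose $b$ with $x_b\neq0$, taking $b\geq1$ if possible. Let $\mathcal A$ be the set of special indices $a$ which are separated from $b$ and have $x_a=0$. At most seven windows are excluded, so $\#\mathcal A\geq\kappa\lambda/2-7M$. The indicator function of the event that $c_x(\sigma_a)=0$ for all $a\in\mathcal A$ is the average of $\B_0(U,x,y)$ over the $y$ supported on $\mathcal A$. For $y\neq0$ the pair $(x,y)$ is $0$-generic, by (G1) if $b\geq1$ and by (G2) if $b=0$. By Proposition~\ref{equi} the event has probability $\ll\ell^{-2\#\mathcal A}$. The sum over $x$ is $\ll\ell^{24M-\kappa\lambda}\leq\LL^{-\kappa/2}$.
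\end{proof}

Given $\PP$, divide each $\Xi_i$ into classes according to the values of the characters at the primes of $S$ and at $p_1,\dots,p_r$. A product $C=C_1\times\dots\times C_j$ of such classes will be called a \emph{cell}. There are at most $d^{k(\#S+r)}=\exp(O(\lambda^2))$ cells. The field $K(\eta,\eta')$ is admissible exactly when $\eta$ and $\eta'$ lie in the same cell. The compositum $K_C$ of these fields for $\eta,\eta'\in C$ is also admissible.

For $j\geq1$, the contribution of each cell to $\B_j(U,x,y)$ is real and non-negative. Indeed, compute all the symbols in $K_C$, and fix the variables other than $\eta_1$ and $\eta_1'$. Since $\Theta_\phi$ is linear in $\phi$, it has the form $t(\eta_1')-t(\eta_1)$, so the sum over $\eta_1,\eta_1'\in C_1$ is the square of an absolute value.

There are $\exp(O(\lambda^2))$ choices of $(j,U,x,y)$. By Proposition~\ref{equi} and Markov's inequality, with probability $1-O(\LL^{-1})$ we have
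\begin{equation}\label{good}
\B_j(U,x,y)\leq\exp(-\LL^{\beta/4})\quad\text{for all $1\leq j\leq k$, all $U$, all $j$-generic $(x,y)$.}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{gridprop}]
Fix $\PP$ satisfying \eqref{good} and the conclusion of Lemma~\ref{levelzero}. Fix also the components $\chi_1,\dots,\chi_r$; the number of ways to do so does not depend on $\PP$. The character \eqref{factor} now depends only on $\eta\in\Xi=\Xi_1\times\dots\times\Xi_k$, and we denote it by $\chi_\eta$. Let $\mu$ be the uniform probability measure on $\Xi$. It suffices to show that the $\eta$ with $\Sel(\chi_\eta)$ infinite have measure $O(\ell^{-k/2})$.

Fix a cell $C\subset\Xi$ and a point $\eta^0\in C$. Put $K=K_C$, $G=\Gal(K/\Q)$ and $\chi^0=\chi_{\eta^0}$. For $\eta\in C$ we have $\chi_\eta=\chi^0\rho_\eta$, where $\rho_\eta$ is a character of $G$.

\smallskip
\emph{Step 1: the matrix.} Let $D_0=\bigoplus_{v\in S}D_v(\chi^0)$ and $D_a=D_{p_a}(\chi^0)$. The subspaces $D_0$ and $W_0$ of $H$ have the same dimension, so they have a common complement $U$. Each is its own orthogonal, so $U^\perp$ is also a common complement. Let $\V'\subset\V$ be the sum of $W_0$ and of the images of the maps $D_a\to W_a$, $w\mapsto w(\tau_a)$. Choose a linear map $y\mapsto w(y)=(w_a)$ from $\V'$ to $\bigoplus_{a\geq0}D_a$, component by component, such that
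\[
w_0\equiv y_0\bmod U^\perp,\qquad w_a(\tau_a)=y_a\quad(a\geq1).
\]
Identify $\V'$ with $\F^n$, where $n\ll\lambda$. Define $\bar\Phi\in M_n(\F[G])$ by
\[
{}^ty\,\bar\Phi\,x=\sum_{\gamma\in G}\bigl\langle\loc(\gamma^{-1}c_x),w(y)\bigr\rangle\,\gamma\qquad(x,y\in\V'),
\]
where $\loc$ is localization at $S$ and at the $\PP_a$.

Since $W^{G_K}=0$, we may regard $\Sel(K,\chi^0)[\pi]$ as a subgroup of $H^1(K,W)$. It lies in $\HH_K$: outside $S\cup\{p_a\}$, either $A_{\chi^0}$ is unramified or \eqref{acyclic} applies. Its elements and their conjugates localize into $\bigoplus D_a$, which is isotropic. So the isomorphism of Lemma~\ref{coord} carries it into the kernel of $\bar\Phi$ on $\V'\otimes\F[G]$. Let $\Phi$ be the lift given by Lemma~\ref{lift}, and put $\Phi(\eta)=\rho_\eta^{-1}(\Phi)\in M_n(\OO)$. Restriction embeds $\Sel(\chi_\eta)$ in the $\rho_\eta^{-1}$-eigenspace of $\Sel(K,\chi^0)$. Hence
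\begin{equation}\label{det}
\det\Phi(\eta)=0\quad\text{if $\eta\in C$ and $\Sel(\chi_\eta)$ is infinite.}
\end{equation}

The reduction of $\Phi(\eta)$ modulo $\pi$ does not depend on $\eta$. Let $Z\subset\V'$ be its kernel. For $x\in Z$, the class $\sum_\gamma\gamma c_x$ is the restriction of the class $c\in\HH_\Q$ with coordinates $x$, so $\loc c$ is orthogonal to $w(\V')$. Let $a$ be special. By Lemma~\ref{local} the map $D_a\to W_a$ is injective, so $w(\V')\supset D_a$. Thus the localization of $c$ at $p_a$ lies in $D_a^\perp=D_a$, and it is trivial if it is unramified. By Lemma~\ref{levelzero}, \emph{every non-zero element of $Z$ is spread}.

\smallskip
\emph{Step 2: character sums.} Let $1\leq j\leq k$. Choose an additive character $\psi_j$ of $\OO/\pi^{j+1}$ with $\psi_j((-\pi)^jt)=\e(t\bmod\pi)$. Let $\mathbf x,\mathbf y\in\OO^n$ be vectors whose reductions form a $j$-generic pair $(x,y)$. We claim that
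\begin{equation}\label{sum}
\Bigl|\E_{\eta\in\Xi}\bigl[\one_C(\eta)\,\psi_j({}^t\mathbf y\,\Phi(\eta)\,\mathbf x)\bigr]\Bigr|\leq\delta,\qquad\text{where }\delta=\exp(-\LL^{\beta/5}).
\end{equation}
Fix $\eta_{j+1},\dots,\eta_k$, and let $f(\eta_1,\dots,\eta_j)$ be the function in brackets. Applying the Cauchy--Schwarz inequality once in each variable gives the box norm inequality (compare \cite{Go})
\[
|\E f|^{2^j}\leq\E_{\eta,\eta'}\prod_{J\subset\{1,\dots,j\}}\mathcal C^{\,j-\#J}f(\eta^J).
\]
Here $\mathcal C$ is complex conjugation, and $\eta^J$ is obtained from $\eta$ by substituting $\eta_i'$ for $\eta_i$ when $i\in J$. The product vanishes unless all the points $\eta^J$ lie in $C$. Suppose that they do, and write ${}^t\mathbf y\Phi\mathbf x=\sum_\gamma\theta_\gamma\gamma$. Then the product is the value of $\psi_j$ at
\[
\sum_\gamma\theta_\gamma\,\rho_\eta(\gamma)^{-1}\prod_{i\leq j}\Bigl(\frac{\eta_i}{\eta_i'}(\gamma)-1\Bigr)\equiv(-\pi)^j\sum_\gamma\theta_\gamma\phi(\gamma)\bmod\pi^{j+1}.
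\]
The right side depends only on $\bar\Phi$. Modulo $\pi$, the last sum is $\langle\loc c_x^\phi,w(y)\rangle$. Since $\phi(1)=0$, formula \eqref{cophi} shows that $c_x^\phi$ is unramified at each $\PP_a$ and that $\loc_Sc_x^\phi\in U$. So by \eqref{tame} the sum equals $\Theta_\phi(x,y)$. It follows that $|\E f|^{2^j}$ is at most the contribution of one cell to $\B_j(U,x,y)$, and hence is at most $\B_j(U,x,y)$. Now \eqref{sum} follows from \eqref{good} and \eqref{ksmall}.

\smallskip
\emph{Step 3: counting.} Let $\mathbf x\in\OO^n$ reduce to a non-zero element $x\in Z$, and put
\[
P_j(\mathbf x)=\mu\{\eta\in C\mid\Phi(\eta)\mathbf x\equiv0\bmod\pi^j\}.
\]
Thus $P_1(\mathbf x)=\mu(C)$. Let $\Y=\Y_j(x)\cap\V'$, and average $\psi_j({}^t\mathbf y\Phi(\eta)\mathbf x)$ over the group of $\mathbf y\in(\OO/\pi^{j+1})^n$ which reduce into $\Y$. The result is $0$ or $1$, and it is $1$ if $\Phi(\eta)\mathbf x\equiv0\bmod\pi^{j+1}$. Now integrate over $\eta\in C$. The vectors $\mathbf y\equiv0\bmod\pi$ contribute $P_j(\mathbf x)/\#\Y$. By Lemma~\ref{spread}, the bound \eqref{sum} applies to all the others. Therefore
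\[
P_{j+1}(\mathbf x)\leq P_j(\mathbf x)/\#\Y+\delta.
\]
We have $\#\Y=\ell^n$ for odd $j$ and $\#\Y\geq\ell^{n-1}$ for even $j$. Hence
\[
P_{k+1}(\mathbf x)\leq\ell^{-nk+k/2}\mu(C)+k\delta.
\]
Summing over all $\mathbf x$ modulo $\pi^{k+1}$ with non-zero reduction in $Z$, we obtain
\[
\sum_{\mathbf x}P_{k+1}(\mathbf x)\leq\#Z\,\bigl(\ell^{k/2}\mu(C)+k\ell^{nk}\delta\bigr).
\]

Suppose that $\det\Phi(\eta)=0$. Then $\Phi(\eta)$ kills a primitive vector $\mathbf x_0$. By the theory of elementary divisors, its kernel modulo $\pi^k$ has at least $\ell^{k-1}\#Z$ elements $\mathbf x'$. So $\eta$ is counted on the left at least $\ell^{k-1}\#Z$ times, once for each vector $\mathbf x_0+\pi\mathbf x'$. With \eqref{det} this gives
\[
\mu\{\eta\in C\mid\Sel(\chi_\eta)\text{ is infinite}\}\leq\ell^{1-k/2}\mu(C)+k\ell^{nk}\delta.
\]
The sum over all cells is at most $\ell^{1-k/2}+\exp(O(\lambda^2))\,\delta$, which is $O(\ell^{-k/2})$.
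\end{proof}

\section{Integrality of Zeta Elements}

In this section $E[\ell]$ is irreducible, and if $\ell=3$ the reduction at $3$ is multiplicative or potentially good. The notation introduced in \S\S4--6 is no longer in force.

Let $S$ be a finite set of primes containing those dividing $\ell N_E$, and let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $S$ and $\infty$. For each finite abelian $\ell$-extension $K/\Q$ unramified outside $S$, Kato has constructed a class
\[
z_{K,S}\in H^1\bigl(G_S,T\otimes\Z_\ell[\Gal(K/\Q)]\bigr)
\]
with the following properties.
\begin{enumerate}
\item[(Z1)] The classes are compatible as $K$ varies. Adding a prime $q$ to $S$ multiplies $z_{K,S}$ by $1-a_qq^{-1}\sigma_q^{-1}+q^{-1}\sigma_q^{-2}$, where $\sigma_q$ is the Frobenius element.
\item[(Z2)] The dual exponential at $\ell$ of the $\chi$-component of $z_{K,S}$ is non-zero if and only if $L(E,1,\chi)\neq0$. For $K=\Q$ it is, up to an $\ell$-adic unit, $L_S(E,1)/\Omega_E$ times the N\'eron differential. Here $L_S$ is the $L$-function without its Euler factors at $S$.
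\end{enumerate}
See \cite[Theorems 12.5, 12.6 and \S13]{Ka}. The classes are integral in this normalization because $E[\ell]$ is irreducible; see also \cite[Theorem 6.1]{Kt} and \cite[\S2]{BH}.

Fix a character $\chi$ of $\ell$-power order, and assume that it is unramified outside $S$. Let $\Q_\infty$ be the cyclotomic $\Z_\ell$-extension of $\Q$, with group $\Gamma$. Let $K_\infty$ be the compositum of $\Q_\infty$ with the field of $\chi$, and put $R=\Z_\ell[[\Gal(K_\infty/\Q)]]$. This is the group ring of a finite abelian $\ell$-group over $\Z_\ell[[\Gamma]]$, so it is a Cohen--Macaulay local ring.

The complex $R\Gamma(G_S,T\otimes R)$ is perfect, and its formation commutes with change of coefficients \cite[Prop.~1.6.5]{FK}. The cohomology of $W$ lies in degrees $1$ and $2$, and $\dim H^1(G_S,W)-\dim H^2(G_S,W)=1$. So the complex has a minimal representative
\[
R^{t+1}\xrightarrow{\ \Phi\ }R^t
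\]
in degrees $1$ and $2$. The zeta elements define a vector $z\in\ker\Phi$. The vector $b$ of signed maximal minors of $\Phi$ also lies in $\ker\Phi$. By \cite[Theorem 12.4]{Ka} the cokernel of $\Phi$ is torsion. Hence
\begin{equation}\label{nu}
z=\nu\,b
\end{equation}
for a unique $\nu$ in the total ring of fractions of $R$. On each component of $R$, the element $\nu$ generates the quotient of the characteristic ideal of $H^1/(z)$ by that of $H^2$. Removing an Euler factor at a prime other than $\ell$ multiplies both ideals by that factor. So these quotients are the ones which Kato's main conjecture \cite[Conjecture 12.10]{Ka} asserts to be trivial.

Kato's divisibility \cite[Theorem 12.5(3)]{Ka}, applied to the twists of the newform of $E$, states that
\begin{equation}\label{rational}
\nu\in R[1/\ell],
\end{equation}
provided that $E$ has finite $\ell$-power torsion over the completions of $K_\infty$ above $\ell$. This proviso holds for potentially good reduction by \cite{Im}. For potentially multiplicative reduction, the Tate curve shows that it can fail only if the mod $\ell$ cyclotomic character of $G_{\Q_\ell}$ equals the quadratic character by which $E$ differs from a Tate curve. That requires $\ell=3$ and additive reduction, which we have excluded.

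\begin{thm}\label{integral}
The element $\nu$ belongs to $R$.
\end{thm}

The idea is to deform $\Phi$, by allowing ramification at orderly primes, until its maximal minors have no common factor. The vector $z$ deforms along with it by (Z1).

Let $\p$ be the kernel of $R\to\F[[\Gamma]]$, which is the radical of $\ell R$. Let $\K$ be the field of fractions of $\F[[\Gamma]]$, and put
\[
\M=(T\otimes R)\otimes_R\K,\qquad\M'=\Hom_\K(\M,\K(1)).
\]
These are the twists of $W\otimes\K$ by two mutually inverse faithful characters of $\Gamma$. Write $H^i=H^i(G_S,\M)$. By \eqref{acyclic}, adding orderly primes to $S$ changes neither these groups nor the complex $R\Gamma(G_S,T\otimes R)$. So if $q\notin S$ is orderly, a homomorphism $h:(\Z/q)^\times\to\F$ defines a cup product map $h\,\cup:H^1\to H^2$.

\begin{lem}\label{cup}
There is an integer $s\geq0$, and for each $n\geq1$ there are distinct orderly primes $q_{1,n},\dots,q_{s,n}\notin S$ congruent to $1$ modulo $\ell^n$ and surjections $h_{i,n}:(\Z/q_{i,n})^\times\to\F$, such that the maps $h_{i,n}\,\cup$ converge as $n\to\infty$ to maps $\delta_1,\dots,\delta_s$ which span $\Hom_\K(H^1,H^2)$.
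\end{lem}

\begin{proof}
No prime splits completely in $\Q_\infty$, so the local $H^0$ and $H^2$ of $\M$ and $\M'$ vanish at the primes of $S$. By Poitou--Tate duality (see \cite[Ch.~5]{Ne} for these coefficients), $H^2$ is dual to the space of classes in $H^1(G_S,\M')$ which are trivial at $S$. Choose cocycles $y_j$ representing a basis of this space, and cocycles $x_i$ representing a basis of $H^1$. The class of $x_i\cup y_j$ is locally trivial. Since $\Z[1/S]$ has trivial class group, there is a continuous cochain $\epsilon_{ij}:G_S\to\K(1)$ with $d\epsilon_{ij}=x_i\cup y_j$. For $\sigma\in G_S$ fixing $\mu_\ell$ and with $W^\sigma=0$, put
\[
\Delta_{ij}(\sigma)=\epsilon_{ij}(\sigma)+\bigl(x_i(\sigma),\ \sigma(\sigma-1)^{-1}y_j(\sigma)\bigr),
\]
where $(\ ,\ )$ is the pairing between $\M$ and $\M'$. This is a continuous function of $\sigma$.

Let $q\notin S$ be an orderly prime modulo which every $v\in S$ is an $\ell$-th power, and let $h$ be a surjection $(\Z/q)^\times\to\F$. For $v\in S\cup\{q\}$ write $y_j=dm_v$ on the decomposition group at $v$. By the explicit description of the duality \cite[I, \S4]{Mi}, the pairing of $h\cup x_i$ with $y_j$ is
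\[
\pm\sum_{v\in S\cup\{q\}}\operatorname{inv}_v\bigl(h\cup(\epsilon_{ij}+x_i\cup m_v)\bigr).
\]
The terms with $v\in S$ vanish, because $h$ is trivial there. At $q$ the cocycle $\epsilon_{ij}+x_i\cup m_q$ is unramified, and its value at a Frobenius element $\sigma_q$ is $\Delta_{ij}(\sigma_q)$. So, after $h$ is multiplied by a suitable element of $\F^\times$, the matrix of $h\,\cup$ is $\Delta(\sigma_q)$.

Let $\Sigma$ be the set of $\sigma\in G_S$ with $W^\sigma=0$ which fix $\mu_{\ell^\infty}$ and the $\ell$-th roots of all $v\in S$. It is not empty, by Lemma~\ref{image}. By the Chebotarev theorem each element of $\Sigma$ is a limit of Frobenius elements of primes $q$ as above, with $q\to1$ in $\Z_\ell$. It therefore suffices to show that the matrices $\Delta(\sigma)$, for $\sigma\in\Sigma$, span the space of all matrices.

Suppose that $\sum t_{ij}\Delta_{ij}$ vanishes on $\Sigma$, with $t_{ij}\in\K$. Let $N\subset G_S$ be the subgroup fixing $\Q(W,\mu_{\ell^\infty})$. For $\sigma_1,\sigma_2\in N$ define $\gamma$ by $\sigma_1\sigma_2=\sigma_2\sigma_1\gamma$. Then $\Sigma\gamma=\Sigma$, and the $x_i$ and $y_j$ vanish on $\gamma$. The relation $d\epsilon_{ij}=x_i\cup y_j$ gives
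\[
\Delta_{ij}(\sigma\gamma)-\Delta_{ij}(\sigma)=\epsilon_{ij}(\gamma)=\bigl(x_i(\sigma_2),y_j(\sigma_1)\bigr)-\bigl(x_i(\sigma_1),y_j(\sigma_2)\bigr).
\]
Hence
\begin{equation}\label{alt}
\sum_{i,j}t_{ij}\Bigl(\bigl(x_i(\sigma_2),y_j(\sigma_1)\bigr)-\bigl(x_i(\sigma_1),y_j(\sigma_2)\bigr)\Bigr)=0\qquad(\sigma_1,\sigma_2\in N).
\end{equation}

The group $G_S/N$ has a central element which acts on $\M$ and $\M'$ by distinct scalars, both different from $1$. So these absolutely irreducible modules are not isomorphic, and their cohomology over $G_S/N$ vanishes. Thus the restrictions to $N$ of the $x_i$ are linearly independent, and so are those of the $y_j$. The $\K$-span of the vectors $((x_i(\sigma))_i,(y_j(\sigma))_j)$, for $\sigma\in N$, is a submodule of $\bigoplus_i\M\oplus\bigoplus_j\M'$. By Schur's lemma no non-zero map to $\M$ or $\M'$ kills it, so it is the whole module. As \eqref{alt} is bilinear in these vectors, we get $\sum t_{ij}(u_i,u_j')=0$ for all $u_i\in\M$ and $u_j'\in\M'$. Therefore all $t_{ij}$ are zero.
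\end{proof}

\begin{proof}[Proof of Theorem~\ref{integral}]
Take primes as in Lemma~\ref{cup}, and put $R_\infty=R[[T_1,\dots,T_s]]$. Adjoin to $K_\infty$ the subfields of degree $\ell^n$ of the fields $\Q(\mu_{q_{i,n}})$. The completed group ring of the resulting extension of $\Q$ is
\[
R_n=R_\infty/\bigl((1+T_i)^{\ell^n}-1\bigr)_{i\leq s},
\]
where $1+T_i$ corresponds to a generator of inertia at $q_{i,n}$ on which $h_{i,n}$ takes the value $1$. The cohomology of $T\otimes R_n$, with the primes $q_{i,n}$ added to $S$, is represented by a matrix $\Phi_n$ over $R_n$. By the uniqueness of minimal complexes we may take $\Phi_n$ to lift $\Phi$. The Euler factor at an orderly prime $q$ is congruent to $2-a_q$ modulo the maximal ideal, so it is a unit. By (Z1), therefore, $z$ lifts to a vector $z_n\in\ker\Phi_n$.

Lift $\Phi_n$ and $z_n$ to the compact ring $R_\infty$ and pass to a convergent subsequence. We obtain $\Phi_\infty$ and $z_\infty$ over $R_\infty$ which reduce to $\Phi$ and $z$ modulo $(T_1,\dots,T_s)$, and which satisfy $\Phi_\infty z_\infty=0$.

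Over $\K$ the kernel and cokernel of $\Phi$ are $H^1$ and $H^2$. The map $H^1\to H^2$ induced by the coefficient of $T_i$ in $\Phi_n$ is the connecting map of the first order deformation of $\M$ in the direction $T_i$. Up to a fixed sign this is $h_{i,n}\,\cup$. So the coefficient of $T_i$ in $\Phi_\infty$ induces $\pm\delta_i$.

Let $\mathcal R$ be the localization of $R_\infty$ at the prime $(\p,T_1,\dots,T_s)$. It is Cohen--Macaulay of dimension $s+1$. The quotient $\mathcal R/\p\mathcal R$ is a regular local ring with coefficient field $\K$ and parameters $T_1,\dots,T_s$. Let $J\subset\mathcal R$ be the ideal of maximal minors of $\Phi_\infty$, and let $r=\dim H^2$. If $r=0$, then $J=\mathcal R$. Otherwise, row and column operations over $\mathcal R/\p\mathcal R$ turn $\Phi_\infty$ into the direct sum of an identity matrix and an $r\times(r+1)$ matrix congruent to $\pm\sum T_i\delta_i$ modulo $(T_1,\dots,T_s)^2$. By Lemma~\ref{cup} the entries of $\sum T_i\delta_i$ are linearly independent linear forms. The initial forms of the maximal minors are thus distinct generic determinants, so the minors have no common factor. Hence $\dim\mathcal R/(J,\ell)\leq s-2$, and $J$ has height at least $2$.

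Away from the zero set of $J$, the matrix $\Phi_\infty$ is surjective and its kernel is freely generated by its vector of minors $b_\infty$. So $z_\infty/b_\infty$ is a regular function there. Since $\mathcal R$ is Cohen--Macaulay and the zero set has codimension at least $2$, this function extends to an element of $\mathcal R$. Setting all $T_i=0$, we find that $\nu\in R_\p$.

Finally, $\ell R$ is $\p$-primary, so $R_\p\cap R[1/\ell]=R$. The theorem now follows from \eqref{rational}.
\end{proof}

\section{Non-Vanishing of Twists of Prime Power Order}

We keep the notation of \S7.

\begin{lem}\label{unit}
Under the hypotheses of Theorem~\ref{thmA}, the element $\nu$ is a unit of $R[1/\ell]$.
\end{lem}

\begin{proof}
In case (b) every twist of the newform of $E$ has complex multiplication. Burungale and Tian \cite[Theorem 2.6]{BT} prove Kato's main conjecture, after inverting $\ell$, for every such newform and every prime $\ell$. This is the assertion.

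In the other cases we use Theorem~\ref{integral}. The ring $R$ is local, so it is enough to show that $\nu$ becomes a unit in one non-zero quotient of $R$.

In case (c) the image of $G_\Q$ in $\Aut T$ contains $\mathrm{SL}_2(\Z_\ell)$. By \cite[Theorem 1.1.2(b)]{BCS}, the $\ell$-adic $L$-function of $E$ then generates the characteristic ideal in $\Z_\ell[[\Gamma]]$ of the dual Selmer group of $E$ over $\Q_\infty$. This is equivalent to Kato's main conjecture for $E$ over $\Q_\infty$ \cite[\S17.13]{Ka}. So the image of $\nu$ in $\Z_\ell[[\Gamma]]$ is a unit.

In case (a) we compute the image $\nu_0\in\Z_\ell$ of $\nu$ under the trivial character. The computation is standard; compare \cite[\S14]{Ka}. The groups $E(\Q)$ and $\Sha(E)$ are finite by Kolyvagin's theorem. Write $\sim$ for equality up to an $\ell$-adic unit, and put $z_0=z_{\Q,S}$. By \eqref{nu},
\[
\nu_0\sim[H^1(G_S,T):\Z_\ell z_0]\big/\#H^2(G_S,T).
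\]
Let $t_v=\#E(\Q_v)[\ell^\infty]$, let $H^1_s=H^1(\Q_\ell,T)/H^1_f(\Q_\ell,T)$, and let $u$ be the number of classes in $H^1(G_S,E[\ell^\infty])$ which are trivial at $S$. Poitou--Tate duality gives
\[
\#H^2(G_S,T)=u\prod_{v\in S}t_v,\qquad\#\Sha(E)\sim u\,[H^1_s:H^1(G_S,T)].
\]
Put $P_v=\#\widetilde E_{\mathrm{ns}}(\F_v)/v$, so that $L_S(E,1)=L(E,1)\prod_{v\in S}P_v$. We have $t_v\sim c_vP_v$ for $v\neq\ell$. The dual exponential maps $H^1_s$ isomorphically onto $c_\ell P_\ell t_\ell^{-1}\Z_\ell$ times the N\'eron differential \cite[\S3.5]{Ru}. By (Z2),
\[
[H^1_s:\Z_\ell z_0]\sim\frac{L(E,1)}{\Omega_E}\prod_{v\in S}\frac{t_v}{c_v},\qquad\text{and so}\qquad\nu_0\sim\frac{L(E,1)}{\Omega_E\,\#\Sha(E)\prod_pc_p}.
\]
Hypothesis (a) says that $\ord_\ell\nu_0\leq0$. Hence $\nu_0$ is a unit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Suppose that $\Sel(\chi)$ is finite. Then $H^1_f(\Q,V_\chi)=0$, and also $H^1_f(\Q,V_{\chi^{-1}})=0$, because the two representations are isomorphic over $\Q_\ell$. Poitou--Tate duality gives $H^2(G_S,V_\chi)=0$. So the specialization of $\Phi$ corresponding to $V_\chi$ has rank $t$, and the specialization of $b$ is non-zero. By \eqref{nu} and Lemma~\ref{unit}, the image of $z$ in $H^1(G_S,V_\chi)$ is non-zero.

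This class does not lie in $H^1_f(\Q,V_\chi)$, and it is trivial at every prime other than $\ell$. Its localization at $\ell$ therefore lies outside $H^1_f(\Q_\ell,V_\chi)$, which is the kernel of the dual exponential. By (Z2) we conclude that $L(E,1,\chi)\neq0$.
\end{proof}

Theorem~\ref{thmA} follows from Theorems~\ref{thmB} and~\ref{thmC} together with \eqref{total}.

\begin{rem}
Conditions (a), (b) and (c) were used only in Lemma~\ref{unit}. They may be replaced by the single assumption that Kato's main conjecture holds for $E$ over $\Q_\infty$. For a curve without complex multiplication and with $L(E,1)=0$, this is all that is needed to extend Theorem~\ref{thmA} to the large supersingular primes.
\end{rem}

\section{An Example -- The Curve $X_0(11)$.}

Let $E$ be the curve
\[
y^2+y=x^3-x^2-10x-20
\]
of conductor $11$. It has $L(E,1)/\Omega_E=1/5$, and $5$ is the only prime degree of a rational isogeny of $E$ \cite{Cr}. So case (a) of Theorem~\ref{thmA} applies to every odd prime $\ell\neq5$, including $\ell=3$ and $\ell=11$.

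\begin{thm}
Let $E=X_0(11)$. For every odd prime $\ell\neq5$ there is a constant $c>0$ such that
\[
\#\{\chi\in\X(\ell)\mid\f\leq X,\ L(E,1,\chi)=0\}\ll\frac X{(\log X)^c}.
\]
In particular, $100\%$ of the cubic twists of $L(E,s)$ are non-zero at $s=1$.
\end{thm}

\end{document}
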